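\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\e}{\mathrm{e}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\im}{Im}
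\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ran}{Ran}

\begin{document}

\title[GOE statistics for random conformal metrics]{The Bohigas--Giannoni--Schmit conjecture for random conformal metrics in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 58J50, 81Q50; Secondary: 35P20, 47B80, 60B20}
\keywords{Random metrics, quantum chaos, level statistics, resolvent estimates, square root cancellation}

\begin{abstract}
We study the Laplacian of a metric $\e^{2W}g$ on a closed manifold of dimension $d$, where $W$ is a Gaussian field with almost $s$ derivatives. For $s\geq10$ and $d\geq1000s^2$ we prove that, almost surely, the unfolded spectrum has the correlation functions and the spacing distribution of the Gaussian orthogonal ensemble. The metric is fixed, and the only average is taken along its spectrum. For every $k$, this yields negatively curved $C^k$ metrics for which the Bohigas--Giannoni--Schmit conjecture holds. The proof combines a resolvent estimate at polynomially small distances from the real axis with an abstract universality theorem for operators driven by local noise.
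\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Random conformal metrics}
Let $(M,g)$ be a smooth, closed and connected Riemannian manifold of dimension $d$. We study the Laplace--Beltrami operator of the random metric
\begin{equation}\label{eq:model}
g_\omega=\e^{2W}g,\qquad W=\alpha\sum_{j\geq0}\omega_j\,(1-\Delta_g)^{-(2s+d)/4}\varphi_j .
\end{equation}
Here $(\varphi_j)$ is a real orthonormal basis of $L^2(M)$, the $\omega_j$ are independent standard Gaussians, and $\alpha>0$. Almost surely $W\in C^{s'}(M)$ for all $s'<s$. The field is sampled once and does not depend on the energy.

Let $0=\lambda_0^2<\lambda_1^2\leq\cdots$ be the eigenvalues of $-\Delta_{g_\omega}$. We unfold them by Weyl's law,
\[
x_j=x(\lambda_j),\qquad x(\lambda)=c_d\vol(g_\omega)\lambda^d,\qquad c_d=(2\pi)^{-d}|\{\xi\in\R^d:|\xi|\leq1\}|,
\]
so that their mean spacing is one. For $O\in C_c(\R^k)$ put
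\[
F_O(x)=\sum_{j_1,\dots,j_k\ \mathrm{distinct}}O(x_{j_1}-x,\dots,x_{j_k}-x),\qquad
\langle O\rangle=\int_{\R^k}O\,\rho^{(k)}_{\rm GOE},
\]
where $\rho^{(k)}_{\rm GOE}$ is the limiting bulk $k$-point function of the Gaussian orthogonal ensemble (GOE) at unit density \cite{Mehta}. We say that a metric \emph{has GOE statistics} if
\begin{equation}\label{eq:GOE}
\lim_{Y\to\infty}\frac1Y\int_0^YF_O(x)\,\rd x=\langle O\rangle
\qquad\text{for all $k\geq1$ and $O\in C_c(\R^k)$.}
\end{equation}
By inclusion--exclusion (see \cite[Chapter 2]{KS}), this implies that the empirical distribution of the spacings $x_{j+1}-x_j$ converges to the GOE spacing law. Bohigas, Giannoni and Schmit \cite{BGS} conjectured this behaviour for generic time-reversal invariant systems with chaotic classical dynamics. Negatively curved manifolds are the standard examples of such systems.

\begin{theorem}\label{thm:main}
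Let $s\geq10$ be an integer, $d\geq1000s^2$ and $\alpha>0$. Then $g_\omega$ has GOE statistics almost surely.
\end{theorem}

Closed hyperbolic manifolds exist in every dimension, and $g_\omega\to g$ in $C^{s-1}$ as $\alpha\to0$. We therefore obtain the following.

\begin{corollary}\label{cor:main}
Let $k\geq2$ and $d\geq1000\max(k+1,10)^2$. On every closed connected $d$-manifold, the metrics with GOE statistics are dense in the space of $C^k$ metrics. In particular, there are $C^k$ metrics of strictly negative sectional curvature with GOE statistics.
\end{corollary}

\subsection{Operators driven by local noise}
The probabilistic part of the proof does not use the geometry. We state it informally here. The hypotheses are listed in Section~\ref{sec:hyp}, and the precise version is Theorem~\ref{thm:abstract}.

\begin{theorem}[Abstract universality]\label{thm:abstract_intro}
Let $H_t$, $0\leq t\leq T$, be a process of real symmetric operators on a finite-dimensional space of functions over a measure space of volume $N$, where $N^{-1/4}\leq T\leq N^{-c}$. Suppose that the increments of $H_t$ are close to multiplication by white noise. Suppose also that, at distance $T$ from the real axis, the resolvent kernel of $H_0$ is bounded and nearly constant on the diagonal, and that its squared modulus has a spectral gap, in the sense of \textup{(H1)--(H5)}. Then the eigenvalues of $H_T$ near zero have GOE statistics as $N\to\infty$.
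\end{theorem}

At frequency $\lambda$ we have $N\asymp\lambda^d$, and the noise is the part of $W$ that oscillates at the wavelength, so that $T\approx\lambda^{-2s}$. We thus need to control the resolvent at a resolution that corresponds to propagation times of order $\lambda^{2s-1}$, far beyond the Ehrenfest time. There are two analytic inputs.

\medskip\noindent
\textbf{(i) A resolvent estimate.} A wave leaving a point spreads over $\lambda^{cd/s}$ cells, and in each cell $W$ gives it a large independent phase. In high dimension the resulting cancellation outweighs the trivial bound for the resolvent. This proves a pointwise local Weyl law at the required resolution (Proposition~\ref{prop:resolvent}).

\medskip\noindent
\textbf{(ii) A spectral gap.} A double commutator identity turns this local Weyl law into a spectral gap that is independent of $\lambda$ (Lemma~\ref{lem:gap}).

\subsection{Comparison of Theorem~\ref{thm:main} with earlier results}
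Our starting point is the paper of Cuenin, Merz and Stefanescu \cite{CMS} on Schr\"odinger operators on closed manifolds whose potentials are randomised at the wavelength. Building on \cite{SSW,Bourgain}, they prove square root cancellation for the Birman--Schwinger operator and deduce that the eigenvalues stay close to those of $-\Delta_g$. Such bounds identify regions without eigenvalues. We work inside the spectrum, at the scale of a single spacing.

For the conjecture itself there are semiclassical derivations in physics \cite{Berry,MHBHA}. The closest rigorous results known to us concern smoothed counting functions, with an average over an ensemble: see Rudnick \cite{Rudnick} and Naud \cite{Naud} for random hyperbolic surfaces of large volume, and Moy \cite{Moy} for the energy-dependent random perturbations introduced by Ingremeau and Vogel \cite{IV}. We know of no earlier proof of \eqref{eq:GOE} for the Laplacian of a fixed negatively curved metric.

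Several ideas in the proof come from elsewhere. Random characteristics were used for local laws by von Soosten and Warzel \cite{vSW}, and the quadratic evolution of the squared resolvent entries is central to the work of Dubova--Yang \cite{DY} and Yau--Yin \cite{YY} on band matrices. Black, Drogin and Hern\'andez \cite{BDH} showed that, for diagonal disorder, fluctuations are governed by the $\ell^4$ norms of the rows of the resolvent. The three quantities that we propagate in Section~\ref{sec:local} (these norms, the entrywise square of the resolvent, and its squared modulus) are also propagated, by a different scheme, in the preprint \cite{OpenAI} on the Anderson model. None of these results is used below. Comparing with a matrix that has a small GOE component by means of eigenvector estimates follows the strategy of \cite{XYYY}, and we rely on the theorem of Landon, Sosoe and Yau \cite{LSY} for that matrix.

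\subsection{Further remarks on Theorem~\ref{thm:main}}
\begin{enumerate}
\item The theorem does not cover $C^\infty$ metrics or low dimensions. We have not optimised the constants $10$ and $1000$.
\item Hyperbolicity of the geodesic flow is not used. The mechanism is scattering by the rough part of the metric. Heuristically, this broadens each level by $\lambda^{2-2s}$, which exceeds the spacing $\lambda^{2-d}$ when $d>2s$. We expect this to be the natural range.
\item The exceptional null set cannot be removed, as the round sphere with $W=0$ shows.
\end{enumerate}

\section{Tools from probability theory}

\subsection{Conventions and Gaussian vectors}
Throughout, $N$ is a large parameter. Constants $c,C>0$, and those implicit in $\lesssim$ and $\asymp$, are independent of $N$. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$. An event is \emph{overwhelming} if its complement has negligible probability. We write $Y\prec Z$ if $\{|Y|\leq N^aZ\}$ is overwhelming for every $a>0$.

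The quantities estimated below depend on parameters (points, times, energies) whose ranges have $N^{-D}$-nets of polynomial size, and they are H\"older continuous in these parameters with polynomial constants. A union bound then turns an estimate for fixed parameters into a uniform one. We do this without comment.

We use two standard facts about centred Gaussian vectors \cite{Bogachev}. First, in a Hilbert space $\|Y\|\prec(\E\|Y\|^2)^{1/2}$. Second, let $\mathsf L$ be a contraction from a Hilbert space into the Cameron--Martin space of $Y$. Then $Y$ has the law of $\mathsf L\omega+Y'$, where $\omega$ is white noise and $Y'$ is an independent Gaussian vector with smaller covariance than $Y$. We say that $\mathsf L\omega$ can be \emph{split off} from $Y$.

\subsection{Matrix martingales}
The following is a continuous-time version of the inequality in \cite{Tropp}. The $\beta_j$ always denote independent Brownian motions.

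\begin{lemma}\label{lem:mart}
Let $Z_t=\int_0^t\sum_jY_j\,\rd\beta_j$, where the $Y_j$ are adapted matrices of size at most $N^C$. If $\|\sum_jY_jY_j^*\|$ and $\|\sum_jY_j^*Y_j\|$ are bounded by a deterministic number $v$, then $\sup_{t\leq t_0}\|Z_t\|\prec(vt_0)^{1/2}$.
\end{lemma}

\begin{proof}
After doubling the size we may assume that the $Y_j$ are Hermitian. The second derivative of $\tr\e^{Z}$ in a direction $Y$ is at most $\tr Y^2\e^Z$. Hence $\e^{-\theta^2vt/2}\tr\e^{\theta Z_t}$ is a supermartingale. Apply the maximal inequality with $\theta=\pm(vt_0)^{-1/2}$.
\end{proof}

\subsection{Matrices with a small GOE component}
Let $\Gamma_n$ be an $n\times n$ GOE matrix whose off-diagonal entries have variance $1/n$. For a real symmetric matrix $V$ let $m_V(z)=n^{-1}\tr(V-z)^{-1}$. Let $\rho_t$ be the density of the free convolution of the spectral distribution of $V$ with the semicircle law of variance $t$.

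\begin{theorem}[{\cite[Theorem 2.2]{LSY}}]\label{thm:LSY}
Fix $a>0$ and $O\in C_c^\infty(\R^k)$. Let $\eta_1\geq n^{-1+a}$, $\eta_2\leq n^{-a}$ and $n^a\eta_1\leq t\leq n^{-a}\eta_2^2$. Suppose that $\|V\|\leq1$ and that $\im m_V(E+\I\eta)\asymp1$ for $|E|\leq\eta_2$, $\eta_1\leq\eta\leq10$. Then, for $|E|\leq\eta_2/2$, the eigenvalues $e_i$ of $V+\sqrt t\,\Gamma_n$ satisfy
\[
\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}O\big(n\rho_t(E)(e_{i_1}-E),\dots,n\rho_t(E)(e_{i_k}-E)\big)=\langle O\rangle+O(n^{-c}).
\]
\end{theorem}

Here we have inserted the classical asymptotics of the GOE itself. In the same situation,
\begin{equation}\label{eq:subord}
\pi\rho_t(E)=\im m_V(\zeta)\quad\text{for some $\zeta$ with $|\zeta-E|\leq\sqrt t$ and $\im\zeta\geq\eta_1$.}
\end{equation}
Indeed, by \cite{Biane} the identity holds at a point $\zeta=E+tm_V(\zeta)$ with $tn^{-1}\tr|V-\zeta|^{-2}\leq1$. The first bound follows from Cauchy--Schwarz. If $\im\zeta<\eta_1$, then $n^{-1}\tr|V-\zeta|^{-2}\gtrsim1/\eta_1$, which is impossible.

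\section{Abstract results}

We first state the hypotheses. We then prove a local law, compute the fourth moments of vectors with energy near zero, and use these to compare the noise with a GOE matrix.

\subsection{Hypotheses}\label{sec:hyp}
Let $(X,\rd x)$ be a measure space of total mass $N$. Let $\cH\subset L^2(X)$ be spanned by finitely many real functions, and let $\Pi$ be the orthogonal projection onto $\cH$. An operator $Z$ on $\cH$ is extended by zero to $L^2(X)$. We write $Z(x,y)$ for its kernel, $Z_x=Z(\cdot,x)$, and $Z\circ Z'$ for the operator on $L^2(X)$ with kernel $Z(x,y)Z'(x,y)$. The pairing $(v,v')=\int vv'$ is bilinear. We assume that $\Pi(x,x)\prec1$ and that $\{\Pi_x\}$ has $N^{-D}$-nets of polynomial size for every $D$. For a signed measure $\nu$ on $X^k$, let $[\nu]$ be the least constant such that all $k$ marginals of $|\nu|$ are at most $[\nu]\,\rd x$.

Fix $b>0$ and a complex number $m$ with $\varrho=\im m>0$. Let $\eps=N^{-b}$ and $N^{-1/4}\leq T\leq\eps^8$. Consider an It\^o process of real symmetric operators on $\cH$,
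\[
\rd H_t=\sum_jA_j\,\rd\beta_j+B\,\rd t,\qquad0\leq t\leq T,\qquad\qquad \cS[Z]:=\sum_jA_jZA_j,
\]
where $H_t$, $B$ and $\sum_jA_j^2$ have norm at most $N^C$. We assume that the following hold on an overwhelming event, for all $t\leq T$.

\begin{itemize}
\item[(H1)] There is a signed measure $\nu_t$ on $X^4$ with $[\nu_t]\lesssim\eps$ such that, for $v_i\in\cH$,
\[
\sum_j(v_1,A_jv_2)(v_3,A_jv_4)=\int v_1v_2v_3v_4\,\rd x+\int v_1\otimes v_2\otimes v_3\otimes v_4\,\rd\nu_t .
\]
\item[(H2)] $\|B\|\lesssim T^{-1/8}$, and $\|Bv\|\lesssim\eps\|v\|+T^{-1/8}\|H_tv\|$ for $v\in\cH$.
\item[(H3)] For $|z-Tm|\leq T\varrho/2$ we have $|(H_0-z)^{-1}(x,y)-m(x,y)|\lesssim\eps$. Here $m(x,y)$ is a deterministic kernel with $m(x,x)=m$, $|m(x,y)|\lesssim1$ and $\int|m(x,y)|^4\rd y\lesssim1$.
\item[(H4)] For the same $z$ and all real $f\in L^2(X)$ of mean zero,
\[
T\iint|(H_0-z)^{-1}(x,y)|^2\,(f(x)-f(y))^2\,\rd x\,\rd y\gtrsim\|f\|_2^2 .
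\]
\item[(H5)] $\im(H_t-\I\eta)^{-1}(x,x)\prec1$ for all $\eta\geq T$.
\end{itemize}

Let $O\in C_c^\infty(\R^k)$. If $H$ has eigenvalues $e_i$, we set $S_n(H)=n^{-1}\int_0^nF_O(x)\,\rd x$, where $F_O$ is formed with the points $x_i=N\varrho e_i/\pi$.

\begin{theorem}\label{thm:abstract}
Assume \textup{(H1)--(H5)}. If $a>0$ is small enough in terms of $b$ and $k$, and $n\asymp N^a$, then $\E|S_n(H_T)-\langle O\rangle|^2\lesssim N^{-c}$. Moreover, the number of eigenvalues of $H_T$ of size $O(n/N)$ is $\prec n$.
\end{theorem}

Multiplying $H_t$ by $\varrho$ and time by $\varrho^2$, we assume in the proof that $\varrho=1$. By (H1) and Cauchy--Schwarz, there is at each time a positive measure $\nu$ on $X^2$ with $[\nu]\lesssim\eps$ such that
\begin{equation}\label{eq:cov}
\sum_j|\tr A_jZ|^2+\Big|\sum_j\tr A_jZA_jZ^\top\Big|\leq2\int|Z(x,x)|^2\rd x+\int|Z|^2\rd\nu .
\end{equation}
We also have, by (H1) and (H2),
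\begin{gather}
\sum_j|(v,A_jv')|^2\lesssim\|v\|_4^2\|v'\|_4^2,\qquad
\|\cS[Z]-\Pi Z^{\rm d}\Pi\|\lesssim\eps\sup_{x,y}|Z(x,y)|,\label{eq:cov2}\\
\|Bv\|\lesssim\eps\|v\|+T^{-1/8}\||H_t|^{1/2}v\|,\label{eq:B}
\end{gather}
where $Z^{\rm d}$ is multiplication by $Z(x,x)$. For \eqref{eq:B}, split $v$ according to whether $|H_t|\leq1$.

\subsection{The local law}\label{sec:local}
Let $P_*$ be the projection of $L^2(X)$ onto the constants. For a resolvent $G=(H_t-z)^{-1}$ with $\eta=\im z>0$, define
\begin{gather*}
P=\eta\,G\circ\bar G,\qquad Q=P-P_*,\qquad K=\eta\,G\circ G,\\
\Lambda=\sup_{x,y}|G(x,y)-m(x,y)|,\qquad\delta_x=\eta\|G_x\|_4^4,\qquad\delta=\sup_x\delta_x .
\end{gather*}
The Ward identity $\eta\|G_x\|_2^2=\im G(x,x)$ shows that the rows of $P$ and $K$ are bounded in $L^1$ when $\Lambda\lesssim1$, and that $|Q1|\leq\Lambda$.

\begin{proposition}\label{prop:local}
Fix $a>0$. Let $T-N^{-1/2}\leq t_*\leq T$, $|z|\leq T/8$ and $\im z\geq N^{-1+a}$. Put $\Psi=\eps^{1/4}+(N\im z)^{-1/2}\log N$. Then $G=(H_{t_*}-z)^{-1}$ satisfies
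\[
\Lambda\prec\Psi,\qquad\delta\prec\Psi^2,\qquad\|Q\|+\|K\|\prec T^{-1}\im z+\Psi^{1/3}.
\]
\end{proposition}

\begin{proof}
Put $z_t=z+(t_*-t)m$, and let $G,\eta,P,\dots$ refer to $(H_t-z_t)^{-1}$. We use the time $u=\log(\im z_0/\im z_t)\leq\log N$, for which $\rd t=\eta\,\rd u$. With time-changed Brownian motions, It\^o's formula reads
\begin{equation}\label{eq:ito}
\rd G=D\,\rd u-\eta^{1/2}\sum_jGA_jG\,\rd\beta_j,\qquad D=\eta\,G(\cS[G]-m-B)G .
\end{equation}

1. We start with $u=0$, where $|z_0-Tm|\leq T/4$. By (H3), $\Lambda\lesssim\eps$ and $|G(x,y)|^4\lesssim|m(x,y)|^4+\eps^2|G(x,y)|^2$, so $\delta\lesssim\eps$. The functions $Q1$ and $K1=\eta\,\partial_zG(x,x)$ are $O(\eps)$, the latter by Cauchy's estimate. By (H4), $(f,Pf)\leq(1-c)\|f\|^2$ for real $f$ of mean zero. Also $P-\re K=2\eta\im G\circ\im G\geq0$. Thus $\re Y\leq1-c$ if $Y$ is the initial value of $Q$ or $K$. Consequently
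\[
\tilde Y_u=\e^{-u}Y\big(1-(1-\e^{-u})Y\big)^{-1}
\quad\text{solves}\quad\partial_u\tilde Y=\tilde Y^2-\tilde Y,\qquad\|\tilde Y_u\|\lesssim\e^{-u}.
\]
Call these solutions $\tilde Q$ and $\tilde K$. We stop the process when equality first occurs in one of
\begin{equation}\label{eq:boot}
\Lambda\leq\Psi^{3/4},\qquad\delta\leq\Psi^2,\qquad\|Q-\tilde Q\|+\|K-\tilde K\|\leq\Psi^{1/3},
\end{equation}
and we improve all three bounds. Before stopping,
\begin{equation}\label{eq:int}
\int(\|Q\|+\|K\|)^\theta\,\rd u\leq C_\theta\qquad(\theta>0).
\end{equation}
By (H2), $\|BG_x\|\lesssim\eps\eta^{-1/2}$. With $h(x)=G(x,x)-m$, \eqref{eq:cov2} therefore gives
\begin{equation}\label{eq:D}
\begin{gathered}
D(x,y)=\eta\int G(x,w)h(w)G(w,y)\,\rd w+O(\eps),\\
\|D_x\|_\infty+\eta^{1/2}\|D_x\|_2\lesssim\Psi^{3/4}.
\end{gathered}
\end{equation}

2. By \eqref{eq:cov2}, the martingale part of $G(x,y)$ has quadratic variation $O(\delta)\,\rd u$, so it is $\prec\Psi$. The drift of $h$ is $Kh+O(\eps)$. For fixed $p\geq2$, interpolation gives $\|K\|_{L^p\to L^p}\lesssim\|K\|^{2/p}$. Gronwall's inequality and \eqref{eq:int} yield $\|h\|_p\prec N^{1/p}\Psi$. The weight $\eta|G_xG_y|$ in \eqref{eq:D} is bounded in $L^1\cap L^\infty$, so $|D(x,y)|\prec N^{1/p}\Psi$. Since $p$ is arbitrary, $\Lambda\prec\Psi$.

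3. By (H1) and the Ward identity,
\begin{equation}\label{eq:bracket}
\eta^2\sum_j|(G_x,A_jG_y)|^2=P^2(x,y)+r(x,y),\qquad\int|r(x,y)|\,\rd y\lesssim\eps,
\end{equation}
where $P^2$ is the operator square. The same holds without the modulus, with $K^2$ in place of $P^2$. Since $\|P_x\|_2^2=\|K_x\|_2^2=\eta\delta_x$, the It\^o correction in $\rd\delta_x$ is at most a constant times
\[
\eta^{-1}(P_x,PP_x)+\eta^{-1}|(\bar K_x,KK_x)|+\eps\lesssim(\|Q\|+\|K\|)\delta+(N\eta)^{-1}+\eps .
\]
The drift $D$ contributes $O(\eta\|G_x\|_4^3\|D_x\|_4)=O(\Psi^{9/4})$, and the decrease of $\eta$ has a favourable sign.

For the martingale part put $f=|G_x|^2\bar G_x$. H\"older's inequality gives $\|Gf\|_\infty\leq\delta/\eta$ and $\|f\|_1\lesssim\delta^{1/2}/\eta$. Hence
\[
\eta\|Gf\|_2^2=\im(\bar f,Gf)\lesssim\delta^{3/2}\eta^{-2},\qquad\|Gf\|_4^2\lesssim\delta^{7/4}\eta^{-5/2}.
\]
By \eqref{eq:cov2}, the quadratic variation of $\delta_x$ has density $O(\eta^3\|G_x\|_4^2\|Gf\|_4^2)=O(\delta^{9/4})$. So the martingale is $\prec\Psi^{9/4}$. Gronwall's inequality now gives $\delta\lesssim(N\im z)^{-1}+\Psi^{17/8}=o(\Psi^2)$ on an overwhelming event.

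4. By \eqref{eq:D}, \eqref{eq:bracket}, the Schur test and $\|QP_*\|\leq\Lambda$, both $Y=Q$ and $Y=K$ satisfy
\[
\rd Y=\big(Y^2-Y+O(\Psi^{3/4})\big)\rd u+\rd\mathcal M,
\]
with the error measured in operator norm. The coefficients of the martingale $\mathcal M$ are sums of operators $\eta^{3/2}(GA_jG)\circ G'$, $G'\in\{G,\bar G\}$, and their conjugates. They are complex symmetric and act on a fixed space of dimension at most $(\dim\cH)^2$.

Let $\|f\|_2=1$ and $Z=GfG'$. By \eqref{eq:cov}, for some measure $\nu'$ with $[\nu']\lesssim1$,
\[
I:=\sum_j\|((GA_jG)\circ G')f\|_2^2=\int\sum_j|(G_x,A_jZ_x)|^2\rd x\leq\iint|G(x,w)|^2|Z(w',x)|^2\,\rd\nu'(w,w')\,\rd x .
\]
We have
\[
\|Z\|_{\HS}^2=\eta^{-2}\tr(\im G\,f\im G\,\bar f)\lesssim\eta^{-3},\qquad|Z(w',x)|^2\leq\eta^{-2}(P|f|)(w')\,(P|f|)(x).
\]
By the second bound and the Schur test, $\iint|G(x,w)|^4|Z(w',x)|^2\rd\nu'\rd x\lesssim\eta^{-3}\delta$. Cauchy--Schwarz gives $\eta^3I\lesssim\delta^{1/2}\leq\Psi$, and Lemma~\ref{lem:mart} gives $\|\mathcal M\|\prec\Psi^{1/2}$. Applying Gronwall's inequality and \eqref{eq:int} to $Y-\tilde Y-\mathcal M$, we obtain $\|Y-\tilde Y\|\prec\Psi^{1/2}$.

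Thus, on an overwhelming event, the process is not stopped before $t_*$.
\end{proof}

The operator $|G(z)|$ is bounded by a constant times a sum of $O(\log N)$ operators $\im G(\re z+\I2^l\im z)$. Proposition~\ref{prop:local} and (H5) therefore imply
\begin{equation}\label{eq:abs}
|H_{t_*}-z|^{-1}(x,x)\prec1\qquad\text{for }|\re z|\leq T/16,\quad\im z\geq N^{-1}.
\end{equation}
By Cauchy--Schwarz, the kernel of $|G|^{1/2}Y|G|^{1/2}$ is then $\prec\|Y\|$ for every operator $Y$.

\subsection{Fourth moments}
For real $v_i\in\cH$ let
\[
p(v_1,v_2,v_3,v_4)=\frac1N\int v_1v_2v_3v_4-\frac{(v_1,v_2)(v_3,v_4)+(v_1,v_3)(v_2,v_4)+(v_1,v_4)(v_2,v_3)}{N^2}.
\]
This symmetric tensor measures the difference between the covariance of white noise and that of a GOE matrix plus a random scalar.

\begin{proposition}\label{prop:four}
Let $c_0=b/40$ and $T-N^{-3/4}\leq t_*\leq T$. Put $\|v\|_*^2=(v,|H_{t_*}-\I/N|v)$. On an overwhelming event,
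\[
|p(v_1,v_2,v_3,v_4)|\leq N^{-c_0}\prod_{i=1}^4\|v_i\|_*\qquad\text{for all real }v_i\in\cH .
\]
\end{proposition}

The error in the local law becomes large as $\im z$ approaches $1/N$. We therefore measure $p$ at an earlier time, in a norm that the flow nearly preserves.

\begin{proof}
Let $a=b/1000$, $n_1=N^{b/8}$ and $t_1=t_*-n_1/N$. For $t_1\leq t\leq t_*$ put
\[
z_l=\I2^lN^{-1+a}+(t_*-t)m,\quad\eta_l=\im z_l,\quad G_l=(H_t-z_l)^{-1},\quad R=\sum_{l=0}^{l_*}\im G_l,
\]
where $l_*=O(\log N)$ and $\eta_{l_*}\geq\|H_t\|$. Write $\eta=\eta_0$, $n=N\eta\in[N^a,2n_1]$ and $\rd t=\eta\,\rd u$. Then \eqref{eq:ito} holds, with this $\eta$, for every $G=(H_t-\zeta)^{-1}$ with $\zeta-z_0$ independent of $t$. We only use $\zeta$ in the region $|\re(\zeta-z_0)|\leq\eta/2$, $\im\zeta\geq\eta/2$. There $|G|\lesssim|G_0|\lesssim R$. By stopping, we may assume that Proposition~\ref{prop:local} and \eqref{eq:abs} apply throughout. If $\im\zeta\leq n_1^2/N$, the proposition holds with $\Psi\prec(N\im\zeta)^{-1/2}$.

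1. We estimate the coefficients of \eqref{eq:ito} relative to $R$. Write $\hat Y=R^{-1/2}YR^{-1/2}$ and $U=R^{-1/2}G$. The normalised coefficients are
\[
\hat D=\eta\,U(\cS[G]-m-B)U,\qquad C_j=\eta^{1/2}UA_jU .
\]
As $|U|^2\lesssim|G|$, we have $\|U\|^2\lesssim1/\im\zeta$, $\|U\|_{\HS}^2\prec N$ and $\||H_t|^{1/2}U\|\lesssim1$. The norm of $\cS[G]-m$ is $\prec n^{-1/2}$ if $\im\zeta\leq n_1^2/N$, and $\prec1$ otherwise. Using \eqref{eq:B}, we get $\|(\cS[G]-m-B)U\|\prec(n\eta)^{-1/2}$ in both cases. Hence
\begin{equation}\label{eq:Dhat}
\|\hat D\|\prec n^{-1/2},\qquad\|\hat D\|_{\HS}\prec1 .
\end{equation}
Let $U'$ and $C_j'$ come from a second such resolvent, or from its conjugate. By \eqref{eq:cov} and \eqref{eq:cov2},
\begin{equation}\label{eq:CC}
\Big\|\sum_jC_j\otimes C_j'\Big\|_{\HS}^2\lesssim\eta^2\sum_{i,j}(\tr RA_iRA_j)^2\lesssim\eta^2\iint R(x,y)^4\prec1 .
\end{equation}
In the last step we used that $\iint|G_l(x,y)|^4$ is $\prec\eta_l^{-2}$ if $\eta_l\leq n_1^2/N$, and $\prec N/\eta_l\lesssim\eta^{-2}$ otherwise.

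2. Let $G,G'\in\{G_l,\bar G_l:l\leq l_*\}$, $L=\eta GG'$ and $Z=UYU'$. We claim that
\begin{equation}\label{eq:bridge}
\eta\int|Z(x,x)|^2\rd x+\eta\int|Z|^2\rd\nu\prec n^{-1/30}\|Y\|_{\HS}^2+n^{-1}|\tr\hat LY|^2 .
\end{equation}
The Schur test gives $\|\im G_k\circ\im G_l\|\prec(\eta_k\eta_l)^{-1/2}$. If $\eta_k,\eta_l\leq n^{1/15}\eta$, then also
\[
0\leq\eta\im G_k\circ\im G_l\leq n^{2/15}\eta\im G_0\circ\im G_0=\tfrac12n^{2/15}(P-\re K).
\]
Since $\|Q\|+\|K\|\prec n^{-1/6}$, the quadratic form of $\eta R\circ R$ is $\prec n^{-1/30}$ on unit vectors of mean zero. The map $\mathcal T:Y\mapsto Z(x,x)$ satisfies $\mathcal{TT}^*=|U|^2\circ|U'|^2\lesssim R\circ R$. This bounds the mean-zero part of $Z(x,x)$. Its mean contributes $\eta N^{-1}|\tr Z|^2=n^{-1}|\tr\hat LY|^2$. For the map into $L^2(\nu)$, the kernel of $\mathcal{TT}^*$ is $|U|^2(x,y)|U'|^2(x',y')$, and its norm is $\prec\eps/\eta$ by the Schur test. This proves \eqref{eq:bridge}.

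3. Let $\mathcal L$ be the family of real and imaginary parts of the operators $L$ from Step 2. It has $O(\log^2N)$ members. We have
\begin{equation}\label{eq:loops}
\eta G_k\bar G_l=\frac{\eta\,(G_k-\bar G_l)}{\I(\eta_k+\eta_l)},\qquad
\eta G_kG_l=\eta\int_0^1(\partial_\zeta G)(z_k+\theta(z_l-z_k))\,\rd\theta .
\end{equation}
The scalar prefactors decrease in modulus with time. Using Cauchy's formula on circles of radius $\eta/2$, we see that for $L\in\mathcal L$ the differential $\rd L$ is a nonpositive multiple of $L\,\rd u$, plus an integral of differentials \eqref{eq:ito} and their conjugates against a measure of bounded variation. The bounds \eqref{eq:Dhat} and \eqref{eq:CC} apply to this second part, and to $\rd R$.

4. Let $p[L]$ and $p[L,L']$ be the contractions of $p$ with one and with two symmetric operators. Set
\[
\Phi_0=\langle p,R^{\otimes4}p\rangle,\qquad\Phi_1=\sum_{L\in\mathcal L}\langle p[L],R^{\otimes2}p[L]\rangle,\qquad\Phi_2=\sum_{L,L'\in\mathcal L}p[L,L']^2,
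\]
and $\Phi=\Phi_0+\varkappa\Phi_1+\varkappa^2\Phi_2$ with $\varkappa=N^{-a/2}$. A summand of $\Phi_i$ is multilinear in $4-2i$ copies of $R$ and $2i$ members of $\mathcal L$. To estimate its It\^o differential at a given time, we use coordinates in which $R$ is the identity at that time. Apart from nonpositive terms, the drift of $\Phi_i$ consists of the following.
\begin{itemize}
\item The drift of one copy of $R$. By \eqref{eq:Dhat} this is $\prec n^{-1/2}\Phi_i$.
\item The drift of one member of $\mathcal L$. By \eqref{eq:Dhat} this is $\prec(\Phi_{i-1}\Phi_i)^{1/2}$.
\item A bracket involving at least one member of $\mathcal L$. By \eqref{eq:CC} and Cauchy--Schwarz this is $\prec(\Phi_{i-r}\Phi_{i-r'})^{1/2}$, where $r,r'\geq0$ and $r+r'\in\{1,2\}$.
\item A bracket of two copies of $R$, if $i\leq1$. Fixing the other indices, we obtain terms $\sum_j\tr C_jYC_j'Y^\top=\eta\sum_j\tr A_jZA_jZ^\top$. By \eqref{eq:cov} and \eqref{eq:bridge} their sum is $\prec n^{-1/30}\Phi_i+n^{-1}\Phi_{i+1}$.
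\end{itemize}
Since $n\varkappa\geq N^{a/2}$, the drift of $\Phi$ is at most $N^{-c}\Phi$.

In the quadratic variation of $\Phi_i$, the members of $\mathcal L$ contribute $\prec\Phi_{i-1}\Phi_i$, by \eqref{eq:CC}. A copy of $R$ contributes terms $\sum_j|\tr C_jY|^2$ with $Y\geq0$ and $\tr Y\leq\Phi_i$. These are $\prec n^{-1/30}\Phi_i^2$ by \eqref{eq:cov} and \eqref{eq:bridge}, because $\|\hat L\|\lesssim1$. So the quadratic variation of $\Phi$ has density at most $N^{-c}\Phi^2$. Applying It\^o's formula to $\log\Phi$, we find $\Phi(t_*)\leq2\Phi(t_1)$ on an overwhelming event.

5. It remains to bound $\Phi(t_1)$. The tensor $p$ is given by a measure $\nu''$ on $X^4$ with $[\nu'']\leq4/N$, and the kernels of $R$ and of all $L\in\mathcal L$ are $\prec1$. Therefore
\[
\Phi_0+\Phi_1\prec N^{-2}\iint|R(x,y)|\prec n_1^{-1/2}.
\]
Each diagonal $L(x,x)$ differs from a constant by $\prec n_1^{-1/2}$. This follows from \eqref{eq:loops} and the local law if $\eta_k,\eta_l\leq n_1^2/N$, and from the Ward identity otherwise. Also $|\tr LL'|\prec N^2/n_1$. Hence $\Phi_2\prec n_1^{-1}$, and $\Phi_0(t_*)\prec n_1^{-1/2}$.

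Finally, $|p(v_1,\dots,v_4)|\leq\Phi_0^{1/2}\prod\|R^{-1/2}v_i\|$, and $R^{-1}\lesssim N^a|H_{t_*}-\I/N|$ at time $t_*$. The claim follows because $b/32-2a>c_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:abstract}}
\begin{proof}
Put $t_0=n^{1/(4k)}/N$, $n_0=n^{1/(2k)}$ and $w=N^{-1+c_0}$. We condition on the past up to time $t_*=T-t_0$, on the event that the preceding results hold for $H'=H_{t_*}$. Let $G'$ be the resolvent of $H'$, and let $\Pi_w=\one(|H'|\leq w)$ have rank $n_w$. Take an independent standard Gaussian $\omega$ and an independent GOE matrix $\Gamma_{n_w}$ on $\Ran\Pi_w$. For $0\leq\tau\leq t_0$ define
\[
\tilde H_\tau=H_{T-\tau}+\sqrt\tau\,\Gamma-\tau\theta,\qquad\Gamma=N^{-1/2}\big(\omega\Pi_w+\sqrt{n_w}\,\Gamma_{n_w}\big),
\]
where $\theta=\re\big(m-N^{-1}\tr\Pi_wG'(\I y_0)\big)\prec1$ and $y_0=N^{-1+c_0/4}$.

1. We first bound a Birman--Schwinger operator. Let $|E|\leq w$, $y\geq n_0/N$ and $\Xi=|H'-E-\I y|^{-1}$. By \eqref{eq:cov2} and \eqref{eq:abs}, the operators $\cS[\Xi]$ and $\E\,\Gamma\Xi\Gamma$ have norm $\prec1$. Lemma~\ref{lem:mart} gives $\|H_{T-\tau}-H'\|\prec t_0^{1/2}$, so (H2) and \eqref{eq:B} hold with $H'$ in place of $H_t$. The same lemma then yields
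\begin{equation}\label{eq:BS}
\|\Xi^{1/2}(\tilde H_\tau-H')\Xi^{1/2}\|\prec(t_0/y)^{1/2}.
\end{equation}
Let $\tilde G$ be the resolvent of $\tilde H_\tau$. By the Neumann series, the kernel of $(\tilde G-G')(E+\I y)$ is $\prec(t_0/y)^{1/2}$, and $\im\tilde G(E+\I y)\leq2\Xi$. For the eigenvalues $e_i$ and real unit eigenvectors $v_i$ of $\tilde H_\tau$, the last inequality implies
\begin{equation}\label{eq:count}
\sum_j\frac{y^2}{(e_j-E)^2+y^2}\prec Ny,\qquad\|v_i\|_*^2\lesssim|e_i|+n_0/N .
\end{equation}
At $\tau=0$ this proves the second assertion of the theorem.

2. Next we treat $\tau=t_0$, conditionally on $\omega\prec1$. The operator $\tilde H_{t_0}$ commutes with $\Pi_w$, and only its part in $\Ran\Pi_w$ contributes to $S_n$. Let $V$ be the restriction of $H'/w$ to this space. For $|\re\zeta|\leq1/2$ and $\eta_1:=(Nt_0)^{1/2}N^{-c_0}\leq\im\zeta\leq1$, the local law gives
\[
\frac{n_w}{Nw}\im m_V(\zeta)=\frac1N\im\tr\Pi_wG'(w\zeta)=1+O(N^{-c}+\im\zeta).
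\]
Indeed, the eigenvalues outside $[-w,w]$ contribute at most $C\im\zeta\cdot N^{-1}\im\tr G'(\I w)$. Taking $\im\zeta$ to be a small constant shows that $n_w\asymp Nw$. So Theorem~\ref{thm:LSY} applies, with $\eta_2=N^{-c_0/10}$ and time $t_0n_w/(Nw^2)\asymp t_0/w$. By \eqref{eq:subord}, the density of eigenvalues in the original units is $(1+O(N^{-c}))N/\pi$. Hence $\E S_n(\tilde H_{t_0})=\langle O\rangle+O(N^{-c})$.

By \eqref{eq:count}, the derivatives $\partial S_n/\partial e_i$ are $\prec Nn_0^{k-1}/n$, and the number of nonzero ones is $\prec n$. By the Gaussian Poincar\'e inequality, the variance of $S_n(\tilde H_{t_0})$ is $\prec Nt_0n_0^{2k-2}/n\leq N^{-c}$. With $\mathcal F=(S_n-\langle O\rangle)^2$ we conclude that $\E\mathcal F(\tilde H_{t_0})\lesssim N^{-c}$.

3. Finally we compare $\tau=0$ with $\tau=t_0$. The function $\mathcal F$ is smooth and symmetric in the eigenvalues. We have $\partial_i\mathcal F=0$ unless $|e_i|\lesssim n/N$, and by \eqref{eq:count}
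\[
|\partial_i\mathcal F|\leq Nn^C,\qquad|\partial_i\partial_j\mathcal F|\leq N^2n^C,\qquad
\mathcal F_{ij}:=\frac{\partial_i\mathcal F-\partial_j\mathcal F}{e_i-e_j}=O\Big(\frac{N^2n^C}{1+N|e_i-e_j|}\Big),
\]
where $C$ depends only on $k$. Let $\Delta_{ij,i'j'}$ be $\sum_l(v_i,A_lv_j)(v_{i'},A_lv_{j'})$ minus the corresponding covariance of $\Gamma$. It\^o's formula and second-order perturbation theory give
\begin{equation}\label{eq:compare}
-\partial_\tau\E\mathcal F(\tilde H_\tau)=\E\Big[\frac12\sum_{i,j}\partial_i\partial_j\mathcal F\,\Delta_{ii,jj}+\frac12\sum_{i\neq j}\mathcal F_{ij}\Delta_{ij,ij}+\sum_i\partial_i\mathcal F\,\big((v_i,Bv_i)+\theta\big)\Big].
\end{equation}
The covariance of $\Gamma$ is $N^{-1}$ times the sum over the three pairings in the definition of $p$, with $(v,\Pi_wv')$ in place of $(v,v')$. Moreover,
\[
\|v\|^2\leq N\|v\|_*^2,\qquad\|(1-\Pi_w)v\|^2\leq w^{-1}\|v\|_*^2,\qquad\|v\|_\infty\prec\|v\|_* .
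\]
So (H1) and Proposition~\ref{prop:four} imply
\[
|\Delta_{ii,jj}|+|\Delta_{ij,ij}|\prec N^{1-c_0}\|v_i\|_*^2\|v_j\|_*^2 .
\]
The first sum in \eqref{eq:compare} is therefore $O(n^CN^{1-c_0})$. In the second we insert
\[
1=\frac{y_0^2}{(e_i-e_j)^2+y_0^2}+\frac{(e_i-e_j)^2}{(e_i-e_j)^2+y_0^2}.
\]
By \eqref{eq:count}, the first fraction contributes $O(n^CN^{3-c_0}y_0^2)=O(n^CN^{1-c_0/2})$. With $\tilde G=\tilde G(e_i+\I y_0)$, the second contributes exactly
\[
-\sum_i\partial_i\mathcal F\,\re\Big(v_i,\Big(\cS[\tilde G]-\frac{\tr\Pi_w\tilde G}{N}\,\Pi_w-\frac2N\Pi_w\tilde G\Pi_w\Big)v_i\Big).
\]
By Step 1, \eqref{eq:cov2} and the local law, this real part equals $\theta+O(n^CN^{-c_0/8})$. It cancels the term $\theta$ in \eqref{eq:compare}. Lastly, $|(v_i,Bv_i)|\lesssim\eps$ by \eqref{eq:B}. Integrating over $\tau$, we obtain
\[
|\E\mathcal F(H_T)-\E\mathcal F(\tilde H_{t_0})|\lesssim n^CN^{-c_0/8},
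\]
which is $O(N^{-c})$ if $a$ is small.
\end{proof}

\section{Compact manifolds}

We fix a large frequency $\lambda$ and put the Laplacian of $g_\omega$ near the energy $\lambda^2$ into the form required by Theorem~\ref{thm:abstract}. The parameters are
\begin{gather*}
\vt=\lambda^{-1/(16s)},\qquad\mu_1=\vt^{-4},\qquad\mu_2=\lambda^{3/4},\qquad q_0=\vt^{-1/8},\\
T=\lambda^{-2s-1/200},\qquad\sigma=\lambda^{-1/(1000d)}.
\end{gather*}

\subsection{Decomposition of the field}\label{sec:decomp}
Let $\sC_\mu=\alpha^2\max(1-\Delta_g,\mu^2)^{-s-d/2}$, so that $W$ has covariance $\sC_1$. By the local Weyl law and Sobolev embedding, a centred Gaussian field with covariance at most $\sC_\mu$ has $C^k$ norm $\prec\mu^{k-s}$ for $k<s$. Write $W=W_1+W_2+W_3$, with independent summands of covariances
\[
\sC_1-\sC_{\mu_1},\qquad\sC_{\mu_1}-\sC_{\mu_2},\qquad\sC_{\mu_2}.
\]
The fields $W_1$ and $W_2$ contain only frequencies up to $\mu_1$ and $\mu_2$, respectively. Until Section~\ref{sec:proof} we condition on $W_1$ and assume $\|W_1\|_{C^{s-1}}\leq R_0$. Constants may depend on $R_0$.

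Let $X$ be $M$ with the metric $\lambda^2\e^{2W_1}g$. Its volume is $N\asymp\lambda^d$. From now on $\Delta$, $\nabla$, $\rd x$ and the distance $|x-y|$ refer to $X$. By Bernstein's inequality, the curvature of $X$ and all its derivatives are $O(\lambda^{-2})$. The injectivity radius is $\gtrsim\lambda$, and the first positive eigenvalue of $-\Delta$ is $\gtrsim\lambda^{-2}$.

The usual parametrix construction gives the following facts about the heat kernel $p_\tau$ of $X$, for $\tau\leq\log^2\lambda$ and up to negligible errors. The kernel and its derivatives obey Gaussian upper bounds. They differ from their Euclidean counterparts, evaluated at $|x-y|$, by $O(\lambda^{-1/2})$ times these bounds. We call the larger of the $L^1$ and $L^\infty$ operator norms the \emph{Schur norm}.

Put $\kappa=(d-2)/2$, $L_0=-\Delta-1$ and
\[
V[w]=\kappa\Delta w+\kappa^2\nabla w\cdot\nabla w+1-\e^{2w}.
\]
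For $w=W_2+W_3$, conjugation by $\e^{\kappa w}$ shows that
\begin{equation}\label{eq:Liouville}
\dim\ker\big(-\Delta_{g_\omega}-\lambda^2(1+\zeta)\big)=\dim\ker\big(L_0+V[w]-\zeta\e^{2w}\big).
\end{equation}

We call $w=W_2+W'$ \emph{admissible} if $W'$ is a centred Gaussian field, independent of $W_2$, with covariance at most $\sC_{\mu_2}$. In that case
\begin{equation}\label{eq:sizes}
\|w\|_{C^4}\prec\lambda^{-1/4},\quad\|W'\|_{C^2}\prec\lambda^{-3s/4},\quad\|\nabla V[w]\|_\infty\prec\lambda^{-6/5},\quad\|\nabla^{k+1}W_2\|_\infty\prec\lambda^{-6/5-k/4}
\end{equation}
for all $k\geq0$, with norms taken on $X$.

\subsection{A resolvent estimate}
Let $\phi_x=\e^{-L_0}\delta_x$, and let $k_\tau(r)=\e^\tau(4\pi\tau)^{-d/2}\e^{-r^2/4\tau}$ be the kernel of $\e^{-\tau L_0}$ on $\R^d$.

\begin{proposition}\label{prop:resolvent}
Let $w$ be admissible and $L=L_0+V[w]$. On an overwhelming event, for all $x,x'\in X$, $|\re z|\leq\lambda^{-1}$ and $T\lesssim\im z\leq1$,
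\[
(\phi_x,(L-z)^{-1}\phi_{x'})=\I\int_0^\infty\e^{\I tz}k_{2+\I t}(|x-x'|)\,\rd t+O(\lambda^{-1/400}).
\]
\end{proposition}

The contour shift in Step 3 below is in the spirit of Lloyd \cite{Lloyd}. Step 4 is a form of Chatterjee's exchangeable pair argument \cite{Chatterjee}.

\begin{proof}
Put $\eta=\im z$, $G=(L-z)^{-1}$, $L_\circ=L_0+V[W_2]$ and $\gamma=(\lambda\vt^2)^{-1}\log^2\lambda$. Define the contraction
\[
\cA=-\I\gamma(L-z-\I\gamma)^{-1}=\int_0^\infty\gamma\e^{-\gamma t}\e^{-\I t(L-z)}\rd t,
\]
and define $\cA_\circ$ in the same way from $L_\circ$. The power $\cA^l$ is the average of $\e^{-\I t(L-z)}$ over a sum $t$ of $l$ independent exponential times of rate $\gamma$. Such a sum exceeds $\lambda\vt^2$ with negligible probability.

1. We first remove the short times. We have
\[
G=\I\int_0^\infty\chi(t)\e^{-\I t(L-z)}\rd t+\cA^dG\cA^d,
\]
where $\chi(t)=1+O((\gamma t)^{2d})$ is the probability that a sum of $2d$ such times exceeds $t$. For $t\leq\vt^{-3}\leq\lambda^{1/50}$, Duhamel's formula, applied to the Euclidean solution in normal coordinates, gives
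\[
(\phi_x,\e^{-\I tL}\phi_{x'})=k_{2+\I t}(|x-x'|)+O(\lambda^{-1/5}).
\]
For $\vt^{-3}\leq t\leq\lambda\vt^2$ the left side is $O(\vt^{d/2}+t\|L-L_\circ\|)=O(\lambda^{-2})$, by Lemma~\ref{lem:spread}. As $|k_{2+\I t}|\lesssim(1+t)^{-d/2}$, it remains to prove that
\[
\cX:=(f_x,Gf_{x'})=O(\lambda^{-1/400}),\qquad\text{where }f_x=\cA^d\phi_x .
\]

2. Cover $M$ by $O(\mu_1^d)$ balls $B_j$ of $g$-radius $\mu_1^{-1}$ such that the $3B_j$ have bounded overlap. In $X$ these balls have radius comparable to $\ell=\lambda\vt^4$. We construct a decomposition $f_x=f_x^\flat+f_x^\sharp$ with
\begin{equation}\label{eq:flat}
\max_j\|\one_{B_j}f_x^\flat\|\prec\lambda^2\vt^{d/2},\qquad\|f_x^\sharp\|\prec\lambda^{-s-1/256}.
\end{equation}

Let $V'\psi$ be the derivative of $V[\cdot]$ at $W_2$ in the direction $\psi$. The first Born term is
\[
\mathcal B\psi=\frac1{\I\gamma}\sum_{l=1}^d\cA_\circ^{l}\,(V'\psi)\,\cA_\circ^{d+1-l}\phi_x .
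\]
By \eqref{eq:sizes}, $\|f_x-\cA_\circ^d\phi_x-\mathcal BW'\|\prec\lambda^{2-3s/2}\leq\lambda^{-s-1}$.

Take a chart of a fixed finite atlas of $M$, with values in a cube of side $2\pi$. Take cutoffs $\psi_0,\psi_1$ in this chart, with $\psi_1\psi_0=\psi_0$ and $\psi_0=1$ on a $g$-ball of fixed radius around $x$. By Lemma~\ref{lem:spread}(i), $\mathcal B((1-\psi_0)W')$ is negligible. Expand $\psi_0W'=\sum_{k\in\Z^d}\hat w_k\mathsf e_k$, where $\mathsf e_k$ is $\psi_1$ times the $k$-th Fourier mode, and define
\[
f_x^\flat=\cA_\circ^d\phi_x+\sum_{|k|\leq\lambda q_0}\hat w_k\mathcal B\mathsf e_k .
\]
The Cameron--Martin space of $W'$ embeds boundedly in $H^{s+d/2}(M)$. Hence, conditionally on $W_2$, for every $\mathcal K\subset\Z^d$ and every bounded operator $Y$ on $L^2(X)$,
\begin{equation}\label{eq:modes}
\Big\|Y\sum_{k\in\mathcal K}\hat w_k\mathcal B\mathsf e_k\Big\|^2\prec\sum_{k\in\mathcal K}(1+|k|)^{-2s-d}\|Y\mathcal B\mathsf e_k\|^2 .
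\end{equation}

In the coordinates of Appendix~\ref{app}, $V'\mathsf e_k=(1+|q|^2)\psi(y)\e^{\I q\cdot y}$, with $|q|\asymp|k|/\lambda$ and $\psi$ as in Lemma~\ref{lem:spread}. A sum of at least $d$ exponential times is smaller than $\ell/\vt=\lambda\vt^3$ with probability $\prec\vt^d$. For the remaining times we apply Lemma~\ref{lem:spread}(ii). We get $\|\one_{B_j}\cA_\circ^d\phi_x\|\lesssim\vt^{d/2}$, and $\|\one_{B_j}\mathcal B\mathsf e_k\|\lesssim\lambda^2\vt^{d/2}$ for $|k|\leq\lambda q_0$. With \eqref{eq:modes}, this proves the first bound in \eqref{eq:flat}.

For $|k|>\lambda q_0$, Lemma~\ref{lem:spread}(i) shows that $\psi\e^{\I q\cdot y}\cA_\circ^{d+1-l}\phi_x$ has frequencies $\gtrsim q_0$, up to a negligible error. The projection $\one(L_\circ\leq1)$ is bounded from $L^2$ into every Sobolev space, so it is negligible on this vector. On the complementary spectral subspace $\gamma^{-1}\cA_\circ$ is bounded. Thus $\|\mathcal B\mathsf e_k\|\lesssim(|k|/\lambda)^2$. By \eqref{eq:modes}, these modes contribute $\prec\lambda^{-s}q_0^{2-s}\leq\lambda^{-s-1/256}$. This proves \eqref{eq:flat}.

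3. We now attach an independent phase to each ball. Let $\theta_j$ be a bump function at scale $\ell$, with values in $[0,1]$, equal to one on $2B_j$ and supported in $3B_j$. Let $\chi_j$ be the projection of $\theta_j^d$ to frequencies at most $\mu_2/2$. It differs negligibly from $\theta_j^d$ in every $C^k$ norm. Put $a_0=\lambda^{-1/4}/\log\lambda$. For coefficients $(c_j)\in\ell^2$, the norm of $a_0\sum_jc_j\chi_j$ in the Cameron--Martin space of $W_2$ is $\lesssim a_0\mu_1^s\|(c_j)\|_{\ell^2}$, and $a_0\mu_1^s\to0$. We may therefore split off from $W_2$ a field $a_0\sum_j\xi_j\chi_j$ with independent standard Gaussians $\xi_j$.

Let $(\tilde\chi_j)$ be a partition of unity subordinate to $(B_j)$. Then
\[
\cX=\sum_jX_j+(f_x^\sharp,Gf_{x'}^\sharp),\qquad X_j=(\tilde\chi_jf_x^\flat,Gf_{x'})+(\tilde\chi_jf_{x'}^\flat,Gf_x^\sharp).
\]
By \eqref{eq:flat}, on an overwhelming event,
\begin{equation}\label{eq:Xj}
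\max_j|X_j|\leq\lambda^3\vt^{d/2}\eta^{-1},\qquad|(f_x^\sharp,Gf_{x'}^\sharp)|\leq\lambda^{-1/380}.
\end{equation}
Let $\E_j$ be the expectation in $\xi_j$ alone. We claim that
\begin{equation}\label{eq:Ej}
|\E_jX_j|\prec\lambda^{-d/2}.
\end{equation}

Let $\xi_j$ be complex, with $|\re\xi_j|\leq\log\lambda$ and $0\leq\im\xi_j\leq1$. By Young's inequality, the first two derivatives of $\theta_j^d$ are bounded by $c\theta_j^d+C\ell^{-d}$, with $c$ as small as we wish. Hence, for both $L$ and $L_\circ$,
\[
\im V\leq-a_0\theta_j^d\im\xi_j+C\ell^{-d}.
\]
Since $\ell^{-d}\ll\eta$, the function $X_j$ is holomorphic in this rectangle, and there $\|G\|\leq2/\eta$ and $\|\cA\|,\|\cA_\circ\|\leq2$. We move the Gaussian integral to $\im\xi_j=1$. The tails and the vertical sides are negligible.

On the new contour $\im V\leq-a_0/2$ in $2B_j$. Let $\theta,\theta'$ be cutoffs at scale $\ell$ supported in $2B_j$, with $\theta'=1$ within distance $c\ell$ of the support of $\theta$. For $v'=(L_\circ-z-\I\gamma)^{-1}v$, the interior gradient estimate gives
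\[
a_0\|\theta v'\|\lesssim\|(L_\circ-z-\I\gamma)\theta v'\|\lesssim\|\theta'v\|+\ell^{-1}\|\theta'v'\| .
\]
As $a_0\ell\geq\lambda^{1/2}$, iteration with nested cutoffs yields $\|\theta\cA_\circ v\|\lesssim(\gamma/a_0)\|\theta'v\|$, up to a negligible multiple of $\|v\|$. Each term of $f_x^\flat$ contains at least $d$ factors $\cA_\circ$, and the other factors are multiplication operators. So $\|\tilde\chi_jf_x^\flat\|\prec\lambda^2(\gamma/a_0)^d$. Since $\gamma/a_0\leq\lambda^{-2/3}$, this proves \eqref{eq:Ej}.

4. Let a superscript $(j)$ indicate that $\xi_j$ has been resampled. The potential $\delta V=L-L^{(j)}$ is bounded by one and is negligible outside $3B_j$. From $G^{(j)}-G=G(\delta V+\delta VG^{(j)}\delta V)G$ and bounded overlap we get
\[
\sum_j|(\phi_x,(G^{(j)}-G)\phi_{x'})|\lesssim1+\eta^{-1}\sum_j\|\one_{3B_j}G\phi_x\|\,\|\one_{3B_j}G\phi_{x'}\|\lesssim\eta^{-3}.
\]
By the resolvent identity and Cauchy's formula, $\cA^{2d}G$ is an integral of resolvents $(L-z')^{-1}$, $\im z'\geq\eta$, against a measure of bounded variation. Therefore
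\begin{equation}\label{eq:influence}
\sum_j|\cX-\cX^{(j)}|\lesssim\eta^{-3}
\end{equation}
on an overwhelming event.

Fix an integer $p\geq1$ and let $\Phi(\zeta)=\bar\zeta|\zeta|^{2p-2}$. We have $\E X_j\Phi(\cX^{(j)})=\E(\E_jX_j)\Phi(\cX)$. Exchanging $\xi_j$ with its copy, we also have
\[
\big|\E X_j\big(\Phi(\cX)-\Phi(\cX^{(j)})\big)\big|\lesssim\E\big(|X_j|+|X_j^{(j)}|\big)\,|\cX-\cX^{(j)}|\,|\cX|^{2p-2}.
\]
Sum over $j$ and use \eqref{eq:Xj}--\eqref{eq:influence}. All the variables have polynomially bounded moments, so the exceptional events contribute negligibly. Up to such terms,
\[
\E|\cX|^{2p}\lesssim\lambda^3\vt^{d/2}\eta^{-4}\,\E|\cX|^{2p-2}+\lambda^{-1/380}\,\E|\cX|^{2p-1}.
\]
Because $d\geq1000s^2$, we have $\lambda^3\vt^{d/2}\eta^{-4}\leq\lambda^{8s+4-d/(32s)}\leq\lambda^{-1}$. Hence $(\E|\cX|^{2p})^{1/2p}\lesssim\lambda^{-1/380}$ for every $p$, and Markov's inequality completes the proof.
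\end{proof}

\subsection{Reduction to finite dimension}
We use a variant of the smooth Feshbach map \cite{BCFS}. Put
\[
\Pi=\one(L_0\leq10\log N),\qquad\cH=\Ran\Pi,\qquad\sh=\Pi\e^{-L_0},\qquad\sr=(1-\sh)L_0^{-1}.
\]
The heat kernel bounds give $\Pi(x,x)\lesssim(\log N)^{d/2}$, and $x\mapsto\Pi_x$ is Lipschitz with polynomial constant. The kernels of $\sh$ and $\sr$ differ by $O(N^{-5})$ from those of $\e^{-L_0}$ and $\int_0^1\e^{-\tau L_0}\rd\tau$. In particular, $\sr$ has bounded Schur norm. For a potential $V$ with $\|V\|_\infty$ small, define
\[
\sJ=(1+\sr V)^{-1},\qquad\sH[V]=L_0\e^{L_0}+\Pi V\sJ\Pi\quad\text{on }\cH .
\]
Then $\sJ-1$ has Schur norm $O(\|V\|_\infty)$. If $V$ is real, $\sH[V]$ is real symmetric. Its first and second derivatives in a direction $\psi$ are
\begin{equation}\label{eq:deriv}
\Pi\sJ^\top\psi\sJ\Pi\qquad\text{and}\qquad-2\Pi\sJ^\top\psi\sJ\sr\psi\sJ\Pi .
\end{equation}
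With $L=L_0+V$, a direct computation gives
\begin{equation}\label{eq:Feshbach}
L\sJ\Pi=\sh\sH[V],\qquad\sJ^{-1}=\sh+\sr L .
\end{equation}
Thus $\sJ$ maps $\ker\sH[V]$ bijectively onto $\ker L$. If $L$ is invertible, then $\sH[V]^{-1}=\sh L^{-1}\sh+\sr\sh$.

We now choose the noise. Let $\mathsf L=(\kappa\Delta-2)^{-1}\e^{\sigma\Delta}$. Its norm from $L^2(X)$ into the Cameron--Martin space of $W_3$ is $O(\lambda^s\sigma^{-d/2})=o(T^{-1/2})$. Hence we can write $W_3=W_3'+\sum_j\beta_j(T)\mathsf Lu_j$, where $(u_j)$ is a real orthonormal basis of $L^2(X)$ and $W_3'$ is independent of the $\beta_j$. For each $t\leq T$ the field
\[
w_t=W_2+W_3'+\sum_j\beta_j(t)\mathsf Lu_j
\]
is admissible. We set
\begin{equation}\label{eq:Ht}
H_t=\sH[V[w_t]]+(T-t)b_0,
\end{equation}
where the real constant $b_0=O(\sigma^{-d})$ is chosen in the next lemma. On the event of negligible probability that $\|w_t\|_{C^2}$ exceeds $\lambda^{-1/5}$, we stop the process (and set $H_t=0$ if this happens at $t=0$).

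\subsection{Verification of the hypotheses}
We choose $b>0$, depending only on $d$, such that $\eps=N^{-b}\geq\sigma^{1/4}$.

\begin{lemma}\label{lem:H12}
For a suitable $b_0$, the process \eqref{eq:Ht} satisfies \textup{(H1)} and \textup{(H2)}.
\end{lemma}

\begin{proof}
By It\^o's formula, $\rd V[w_t]=\sum_j\psi_j\rd\beta_j+\mathsf v\,\rd t$, where
\[
\psi_j=\e^{\sigma\Delta}u_j+(2\kappa^2\nabla w_t\cdot\nabla+2-2\e^{2w_t})\mathsf Lu_j,\qquad
\mathsf v=\sum_j\big(\kappa^2|\nabla\mathsf Lu_j|^2-2\e^{2w_t}(\mathsf Lu_j)^2\big).
\]
By \eqref{eq:deriv},
\[
A_j=\Pi\sJ^\top\psi_j\sJ\Pi,\qquad B+b_0=\Pi\sJ^\top\Big(\mathsf v-\sum_j\psi_j\sJ\sr\psi_j\Big)\sJ\Pi .
\]
The kernel $\sum_j\psi_j(x)\psi_j(x')-p_{2\sigma}(x,x')$ has Schur norm $\prec\lambda^{-1/4}$, and it is pointwise $\prec\sigma^{-d/2}\lambda^{-1/4}$.

1. Up to a measure $\nu$ with $[\nu]\prec\lambda^{-1/4}$, the left side of (H1) is therefore
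\[
\iint v_1(x)v_2(x)\,v_3(x')v_4(x')\,p_{2\sigma}(x,x')\,\rd x\,\rd x'.
\]
The operator $\mathsf k=1-(1-\Pi)(1-\e^{\sqrt\sigma\Delta})^l$ is the identity on $\cH$. For a large constant $l$, its kernel is a finite combination of heat kernels at times comparable to $\sqrt\sigma$, up to $O(N^{-3})$. Write
\[
v_i(x')=v_i(x)+\int(\mathsf k(x',y)-\mathsf k(x,y))v_i(y)\,\rd y\qquad(i=3,4).
\]
Since $\mathsf k$ varies at scale $\sigma^{1/4}$ and $p_{2\sigma}$ is concentrated at scale $\sigma^{1/2}$, the error terms define a measure $\nu$ with $[\nu]\lesssim\sigma^{1/4}$. This proves (H1).

2. By the heat kernel asymptotics, $\mathsf v$ is within $O(\lambda^{-1/5})$ of a constant of size $O(\sigma^{-d})$. The product of two Euclidean Gaussians is a Gaussian. Hence, with errors $O(\lambda^{-1/5})$ in operator norm,
\[
\sum_j\psi_j\sJ\sr\psi_j\approx\int_0^1\e^\tau p_{2\sigma}\circ p_\tau\,\rd\tau\approx\int_0^1\frac{\e^\tau}{(4\pi(2\sigma+\tau))^{d/2}}\exp\Big(\frac{2\sigma\tau}{2\sigma+\tau}\Delta\Big)\rd\tau .
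\]
So $B+b_0=\mathsf b(L_0)+O(\lambda^{-1/5})$ for a deterministic real function $\mathsf b$ with $|\mathsf b|+|\mathsf b'|\lesssim\sigma^{-d}$. Put $b_0=\mathsf b(0)$. Since $\|L_0v\|\lesssim\|H_tv\|+\lambda^{-1/5}\|v\|$ and $\sigma^{-d}=\lambda^{1/1000}$, (H2) follows.
\end{proof}

Let $m(x,y)$ be the Euclidean kernel of $\e^{-L_0}(L_0-\I0)^{-1}$ at the distance $r=|x-y|$, that is,
\[
m(x,y)=\I\int_0^\infty k_{2+\I t}(r)\,\rd t+\int_1^2k_\tau(r)\,\rd\tau .
\]
It is $O((1+r)^{-(d-1)/2})$, so it has the properties required in (H3). Its imaginary part is a multiple of the Fourier transform of the measure on the unit sphere:
\begin{equation}\label{eq:Imm}
\im m(x,y)=\varrho\Big(1-\frac{r^2}{2d}+O(r^4)\Big),\qquad\varrho=\frac{\pi d}2c_d .
\end{equation}

\begin{lemma}\label{lem:H35}
The process \eqref{eq:Ht} satisfies \textup{(H3)} and \textup{(H5)}.
\end{lemma}

\begin{proof}
Let $V=V[w_t]$, $T\lesssim\eta=\im z\leq c$ and $|\re z|\lesssim\sigma^{-d}T$. This range allows for the shift $(T-t)b_0$. By \eqref{eq:Feshbach},
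\[
G':=\sH[V-z]^{-1}=\sh(L-z)^{-1}\sh+\sr\sh .
\]
By Proposition~\ref{prop:resolvent}, the kernel of $G'$ is bounded, and it equals $m(x,y)+O(\lambda^{-1/400})$ if $\eta\asymp T$.

Let $G=(\sH[V]-z)^{-1}$. By \eqref{eq:deriv}, $\|G^{-1}-G'^{-1}\|\leq\theta\eta$ with $\theta\lesssim(\lambda^{-1/5}+|z|)|z|/\eta$, which is small. The resolvent identity gives $\|G'_y\|\leq2\|G_y\|$, and then the Ward identity gives
\[
|G(x,y)-G'(x,y)|\leq2\theta\sup_x\im G(x,x).
\]
So the kernel of $G$ is bounded. This proves (H5) for $\eta\leq c$, and for larger $\eta$ it is trivial. If $\eta\asymp T$, then $\theta\leq\lambda^{-1/6}$, and (H3) follows.
\end{proof}

\begin{lemma}\label{lem:gap}
The process \eqref{eq:Ht} satisfies \textup{(H4)}.
\end{lemma}

\begin{proof}
Let $V=V[w_0]$, $L=L_0+V$, $G=(H_0-z)^{-1}$, $Y_0=(\im z)^{1/2}G$ and $Y=\sJ Y_0$. Let $f$ be smooth and real, with mean zero and $\|f\|_2=1$. We have to show that $\|[f,Y_0]\|_{\HS}\gtrsim1$. The rows and columns of $Y_0$ are bounded in $L^2$, and $\sJ-1$ has Schur norm $o(1)$. So it suffices to show that $\|[f,Y]\|_{\HS}\gtrsim1$.

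1. By \eqref{eq:Feshbach}, $LY=(\im z)^{1/2}\sh(1+(z-Tb_0)G)$, so $\|LY\|_{L^2\to C^2}+\|LY\|\leq\lambda^{-9}$. Elliptic regularity gives $\|Y\|_{L^2\to C^3}\lesssim1$. The kernel of $YY^*=\sJ(\im G)\sJ^\top$ is thus bounded in $C^3$ in its first variable. By (H3) it equals $\im m(x,y)+o(1)$. Interpolation and \eqref{eq:Imm} show that, on the diagonal,
\begin{equation}\label{eq:jets}
YY^*=\varrho+o(1),\qquad\nabla_xYY^*=o(1),\qquad\nabla_x^2YY^*=-\frac\varrho d\,\mathrm{Id}+o(1).
\end{equation}

2. Let $h$ be the mean-zero solution of $(\Delta^2-\frac4d\Delta)h=f$. By the spectral theorem and Bochner's formula,
\[
\|\nabla^2h\|_2+\|\nabla\Delta h\|_2+\|\Delta^2h\|_2\lesssim1,\qquad\|\nabla h\|_2\lesssim\lambda .
\]
Put $D=[L,h]=-2\nabla h\cdot\nabla-\Delta h$. Then
\[
[L,D]=4\nabla^2h:\nabla^2+4\nabla\Delta h\cdot\nabla+\Delta^2h+4\,\mathrm{Ric}(\nabla h,\nabla)+2\nabla h\cdot\nabla V .
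\]
The last two terms have coefficients of size $o(1)$ in $L^2$, by \eqref{eq:sizes}. Let $Z=[L,D]Y$. By Step 1, $\|Z\|_{\HS}\lesssim1$, and by \eqref{eq:jets}
\[
\langle fY,Z\rangle_{\HS}=\tr f[L,D]YY^*=\varrho\int f\Big(\Delta^2h-\frac4d\Delta h\Big)+o(1)=\varrho+o(1).
\]

3. On the other hand,
\[
\langle Yf,Z\rangle_{\HS}=\langle LYf,DY\rangle_{\HS}-\langle Yf,DLY\rangle_{\HS}=o(1).
\]
Indeed, $\|LYf\|_{\HS}\leq\|LY\|\|\Pi f\|_{\HS}\prec\lambda^{-9}$, $\|DY\|_{\HS}\lesssim\lambda$, $\|Yf\|_{\HS}\lesssim1$ and $\|DLY\|_{\HS}\lesssim\lambda^{-8}$. Thus $\langle[f,Y],Z\rangle_{\HS}=\varrho+o(1)$, and Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
\begin{proof}
By linearity, positivity and approximation, it suffices to prove \eqref{eq:GOE} almost surely for one nonnegative $O\in C_c^\infty(\R^k)$.

Lemmas~\ref{lem:H12}--\ref{lem:gap} show that Theorem~\ref{thm:abstract} applies to $H_T=\sH[V[w]]$, where $w=W_2+W_3$. By \eqref{eq:Liouville} and \eqref{eq:Feshbach}, for $|\zeta|\leq\lambda^{-1}$ the multiplicity of $\lambda^2(1+\zeta)$ as an eigenvalue of $-\Delta_{g_\omega}$ is $\dim\ker\sH[V[w]-\zeta\e^{2w}]$. By \eqref{eq:deriv}, the $\zeta$-derivative of this operator is $-1+O(\lambda^{-1/5})$. So each eigenvalue $e_i$ of $H_T$ near zero corresponds to exactly one $\zeta_i=(1+O(\lambda^{-1/5}))e_i$, and conversely. Also $\lambda^d\vol(g_\omega)=(1+O(\lambda^{-1/5}))N$. In view of \eqref{eq:Imm}, the unfolded eigenvalues near $x(\lambda)$ are
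\[
x(\lambda)+\big(1+O(\lambda^{-1/5})\big)\frac{N\varrho e_i}\pi .
\]
Let $n\asymp\lambda^{ad}$ with $a$ small. The number of relevant eigenvalues is $\prec n$, so
\[
\frac1n\int_0^nF_O(x(\lambda)+x)\,\rd x=S_n(H_T)+O(n^C\lambda^{-1/5})
\]
on an overwhelming event.

We now remove the conditioning. Let $\Omega=\{\|W\|_{C^{s-1}}\leq R_0-1\}$. This event does not depend on $\lambda$. On $\Omega$ we have $\|W_1\|_{C^{s-1}}\leq R_0$ except with negligible probability, and $F_O(x)$ is polynomially bounded in $x$ by the min-max principle. Therefore
\begin{equation}\label{eq:window}
\E\,\one_\Omega\Big|\frac1n\int_0^nF_O(x(\lambda)+x)\,\rd x-\langle O\rangle\Big|\lesssim\lambda^{-c}.
\end{equation}
Integrate against $\rd(\lambda^d)$ over a dyadic interval, keeping $n$ fixed. The sliding average changes the integral of $F_O$ only on two end intervals of length $n$. By \eqref{eq:window}, these contribute $O(n)$ in expectation. Summing over dyadic intervals, we obtain
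\[
\E\,\one_\Omega\Big|\frac1{x(\lambda)}\int_0^{x(\lambda)}F_O(x)\,\rd x-\langle O\rangle\Big|\lesssim\lambda^{-c}.
\]
The right side is summable along $\lambda=i^{2/c}$, $i=1,2,\dots$, so the averages converge along this sequence almost surely on $\Omega$. The ratio of consecutive terms of the sequence tends to one and $F_O\geq0$. Hence the full limit exists and equals $\langle O\rangle$. Finally, $\mathbf P(\Omega)\to1$ as $R_0\to\infty$.
\end{proof}

\appendix

\section{Non-concentration at short times}\label{app}

We prove the deterministic propagation estimate used in Proposition~\ref{prop:resolvent}. It is a rough analogue of the fact that multiplication by a plane wave does not affect the dispersive estimate on $\R^d$; see \cite{JSS}.

Fix $x\in X$, and take a chart of a fixed finite atlas that contains a $g$-ball of fixed radius around $x$. Let $y\in\R^d$ be an affine function of the chart coordinates such that $y=0$ at $x$ and the metric of $X$ is Euclidean there. By \eqref{eq:sizes} and Bernstein's inequality, on an overwhelming event,
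\begin{equation}\label{eq:coeff}
L_\circ=-\Delta_y-1+\sum_{|\beta|\leq2}c_\beta(y)\partial^\beta,\qquad|\partial^{\beta'}c_\beta|\lesssim\lambda^{-1-(|\beta'|-1)/5}\quad(\beta'\neq0),
\end{equation}
and $|c_\beta(y)|\lesssim(1+|y|)/\lambda$ for $\beta\neq0$. Put $U_t=\e^{-\I tL_\circ}$.

\begin{lemma}\label{lem:spread}
Assume \eqref{eq:coeff}.
\begin{itemize}
\item[(i)] For $0\leq t\leq\lambda\vt^2$, and up to negligible errors in $L^2$, the function $U_t\phi_x$ is supported in $|y|\leq\lambda\vt$ and has frequencies at most $2q_0^{1/2}$.
\item[(ii)] Let $t,t'\geq0$ and $\tau=t+t'\in[\vt^{-3},\lambda\vt^2]$. Let $|q|\lesssim q_0$, and let $\psi$ be supported in the chart, with $|\partial^\beta\psi|\lesssim\lambda^{-|\beta|/5}$ for all $\beta$. Then, for every ball $B\subset X$ of radius $O(\tau\vt)$,
\[
\|\one_BU_t\,\psi\e^{\I q\cdot y}\,U_{t'}\phi_x\|\lesssim\vt^{d/2}.
\]
\end{itemize}
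\end{lemma}

\begin{proof}
Fix $\tau\in[\vt^{-3},\lambda\vt^2]$. We measure positions $y$ in units of $\tau\vt$ and frequencies $\xi$ in units of $\vt$. Consider symbols supported in $|y|\lesssim\tau q_0$, $|\xi|\lesssim q_0$ whose derivatives of all orders are bounded in these units. The free flow $(y,\xi)\mapsto(y+2t\xi,\xi)$, $|t|\leq\tau$, preserves this class. Since $\tau\vt^2\geq\vt^{-1}$ and $\lambda^{1/5}\geq\vt^{-2}$, the Weyl calculus \cite[Chapter 4]{Zworski} applies to these symbols, to $\psi$ and to the $c_\beta$, with effective Planck constant $\vt$.

Say that a bounded family of vectors $v$ is \emph{localised} in a set $\Omega$ if $v-\Op(a)v$ is negligible for some symbol $a$ supported within distance $O(1)$ of $\Omega$. Multiplication by $\psi\e^{\I q\cdot y}$ translates such a set by $(0,q)$. We claim that $U_t$, $0\leq t\leq\tau$, transports it by the free flow.

For $a_t(y,\xi)=a(y-2t\xi,\xi)$ we have $\partial_t\Op(a_t)+\I[-\Delta_y,\Op(a_t)]=0$. By \eqref{eq:coeff}, the commutator with the other terms of $L_\circ$ has, up to a negligible operator, a symbol supported in the support of $\nabla a_t$ and of size
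\[
\frac{q_0^2}{\lambda}\cdot\frac1\vt+\frac{\tau q_0^2}{\lambda}\cdot\frac1{\tau\vt}\lesssim\frac{\vt^{3/4}}\tau .
\]
Choose symbols $a^1,a^2,\dots$, supported within distance $O(1)$ of $\Omega$, such that $v-\Op(a^i)v$ is negligible and $a^i=1$ near the support of $a^{i+1}$. Put $n_i=\sup_{0\leq t\leq\tau}\|(1-\Op(a_t^i))U_tv\|$. Duhamel's formula gives $n_i\lesssim\vt^{3/4}n_{i+1}$, up to a negligible term. Iterating, we find that $n_1$ is negligible, which proves the claim.

By the heat kernel bounds, $\phi_x$ is localised in $\{y=0,\ |\xi|\leq q_0^{1/2}\}$. Taking $\tau=\lambda\vt^2$ gives (i).

In (ii), the part of $\phi_x$ with frequency $\xi$ arrives within $O(\tau\vt)$ of the point $2\tau\xi+2tq$. So only the frequencies in one ball of radius $O(\vt)$ can reach $B$. Split $\phi_x$ by a smooth frequency cutoff adapted to that ball. The outer part contributes negligibly. The inner part has $L^2$ norm $O(\vt^{d/2}\|\phi_x\|_1)=O(\vt^{d/2})$.
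\end{proof}

\end{document}
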